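# The exponent detects semisimplicity, and Cauchy's theorem for finite tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-dimensional complex Hopf algebra has finite exponent only if it is semisimple. This answers a 1999 question of Etingof and Gelaki; we also answer its positive characteristic part. We then show that the dimension and the quasi-exponent of every finite-dimensional complex Hopf algebra have the same prime divisors. Both results are proved for arbitrary finite tensor categories. As applications, every complex finite tensor category of prime Frobenius–Perron dimension is semisimple and pointed, and every non-rational, simple, self-dual, $\mathbb N$-graded, $C_2$-cofinite vertex operator algebra has a logarithmic module.

## 1. Introduction

Let $H$ be a finite-dimensional Hopf algebra and $u$ the Drinfeld element of its double $D(H)$. Etingof and Gelaki defined $\exp(H)$ as the order of $u$ [EG1], and $\operatorname{qexp}(H)$ as the least $N$ such that $u^N$ is unipotent [EG2].

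For a braided finite tensor category $\mathcal B$ with braiding $c$, write
$$M_{U,V}=c_{V,U}\,c_{U,V}$$
for the monodromy. Over $\mathbb C$ there is a least $N=N(\mathcal B)\ge1$ such that all $M_{U,V}^N$ are unipotent [E1, Thm. 4.1]. The quasi-exponent of a finite tensor category $\mathcal C$ is $\operatorname{qexp}(\mathcal C)=N(\mathcal Z(\mathcal C))$, where $\mathcal Z$ is the Drinfeld center. One has $\operatorname{qexp}(\operatorname{Rep}H)=\operatorname{qexp}(H)$ [E1, Prop. 6.1]. We call $\mathcal B$ *non-degenerate* if its Müger center is trivial. Drinfeld centers are non-degenerate.

### Previous results

**Finiteness of the exponent.** Etingof and Gelaki asked whether semisimplicity of $u$ forces $H$ and $H^*$ to be semisimple, both in characteristic zero and in characteristic $p$ [EG1, Question 5.3]. They introduced the quasi-exponent because the exponent of a non-semisimple complex Hopf algebra is "usually (and possibly always) infinite" [EG2]. Infinitude was known for pointed Hopf algebras [EG1], and more generally when the coradical is a Hopf subalgebra [LZ, L1].

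**Cauchy's theorem.** For semisimple complex $H$, the numbers $\exp(H)$ and $\dim H$ have the same prime divisors [EG1, KSZ]. This was extended to semisimple quasi-Hopf algebras [NS] and, using the global dimension, to spherical fusion categories [BNRW]. To my knowledge neither implication was known without semisimplicity. The bounds on the quasi-exponent in [EG1, Thm. 4.8] and [E1] involve the dimensions of simple objects of the center, which need not divide the dimension of the category.

**Prime dimension.** Complex fusion categories of prime Frobenius–Perron dimension are pointed [ENO, Cor. 8.30]. The same is conjectured for all finite tensor categories. Partial results are in [E2, §7].

### New results

**Theorem A.** *Let $\mathcal B$ be a non-degenerate braided finite tensor category over an algebraically closed field $k$. If $M^N=\mathrm{id}$ for some positive integer $N$ invertible in $k$, then $\mathcal B$ is semisimple. Over $\mathbb C$, the category $\mathcal B$ is semisimple if and only if all $M_{U,V}$ are diagonalizable.*

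Let $\overline{\mathbb Z}$ be the ring of algebraic integers.

**Theorem B.** *Let $\mathfrak p$ be a maximal ideal of $\overline{\mathbb Z}$ over a prime $p$. For every non-degenerate braided finite tensor category $\mathcal B$ over $\mathbb C$,*
$$\operatorname{FPdim}(\mathcal B)\in\mathfrak p\iff p\mid N(\mathcal B).$$
*Hence, for every finite tensor category $\mathcal C$ over $\mathbb C$, we have $\operatorname{FPdim}(\mathcal C)\in\mathfrak p$ if and only if $p\mid\operatorname{qexp}(\mathcal C)$.*

No pivotal structure or integrality is assumed.

**Theorem C.** *Every finite tensor category over $\mathbb C$ of prime Frobenius–Perron dimension $p$ is equivalent to $\operatorname{Vec}_{\mathbb Z/p}^{\omega}$ for some $3$-cocycle $\omega$. In particular, complex quasi-Hopf algebras of prime dimension are semisimple.*

**Corollary D.** *Let $H$ be a finite-dimensional Hopf algebra over an algebraically closed field $k$.*

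1. *If $u$ is semisimple, then $H$ and $H^*$ are semisimple.*

*If $k=\mathbb C$, then moreover:*

2. *$\exp(H)<\infty$ if and only if $H$ is semisimple.*
3. *$\operatorname{qexp}(H)$ and $\dim H$ have the same prime divisors.*
4. *Every prime dividing the order of $S^2$ divides $\dim H$. In particular, $S^2$ has odd order if $\dim H$ is odd.*
5. *If $H$ is pointed, then $\dim H$ and $|G(H)|$ have the same prime divisors. Thus every prime dividing the dimension of a finite-dimensional Nichols algebra over a finite group $G$ divides $|G|$.*

**Corollary E.** *Let $V$ be a simple, $\mathbb N$-graded, self-contragredient, $C_2$-cofinite vertex operator algebra. If $L(0)$ is diagonalizable on every grading-restricted generalized $V$-module, then $V$ is rational.*

A related rationality criterion, in terms of modular invariance, is given in [WY]. We do not prove Kashina's conjecture that $\exp(H)$ divides $\dim H$ for semisimple $H$; see [L2] for the group-theoretical case.

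### Method

The trace of a rotation of $p$-power order is congruent to the dimension of the space it acts on. This idea comes from the semisimple proofs [KSZ, NS], where the traces are periodic in the number $n$ of tensor factors. Without semisimplicity, periodicity fails. For Hopf algebras, the indicators of [KMN] are only quasi-polynomial in $n$ [S1].

We prove quasi-polynomiality of suitable braid traces on tensor powers of projective objects (§3). The key observation is that $p^j\to0$ $p$-adically. So a single number, the constant term of one polynomial, controls all primes $p\nmid N$ at once, and it can be computed using large primes (§5).

The converse (§6) uses a different idea. The full twist on $n$ strands has an $n$-th root defined over a field independent of $n$. Galois theory then forces a $p$-adic vanishing, and positivity of Frobenius–Perron dimensions excludes cancellation.

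## 2. Preliminaries

We follow [EGNO] and suppress associators. Duals have $\mathrm{ev}_W:W^*\otimes W\to\mathbf 1$ and $\mathrm{coev}_W:\mathbf 1\to W\otimes W^*$, and $(U\otimes V)^*=V^*\otimes U^*$. The eigenvalues of an endomorphism are the roots of its minimal polynomial. Congruences modulo $\mathfrak p$ are taken in the localization $\overline{\mathbb Z}_{\mathfrak p}$. Every $p$-power root of unity is $\equiv1$.

Throughout, $\mathcal B$ is a braided finite tensor category and $D=\operatorname{FPdim}(\mathcal B)$.

### 2.1. Cited facts

**(F1)** The center $\mathcal Z(\mathcal C)$ is non-degenerate of dimension $\operatorname{FPdim}(\mathcal C)^2$. The forgetful functor preserves projectives, so $\mathcal C$ is semisimple if $\mathcal Z(\mathcal C)$ is [EGNO, §§6.1, 7.16, 8.6].

**(F2)** Write half-braidings as $\gamma_W:X\otimes W\to W\otimes X$. If $\mathcal B$ is non-degenerate, then $\mathcal B\boxtimes\mathcal B^{\rm rev}\to\mathcal Z(\mathcal B)$ is an equivalence [S2]. In particular, every central object is a quotient of some $U\otimes V$ with half-braiding
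$$\gamma_W=(c_{U,W}\otimes1)(1\otimes c_{W,V}^{-1}).$$

**(F3)** For $P\in\mathcal B$, let $(X,\gamma)$ be the free central object on $P$, with unit $\eta:P\to X$. The maps
$$i_W=(\mathrm{ev}_W\otimes1)(1\otimes\gamma_W)(1\otimes\eta\otimes1):W^*\otimes P\otimes W\to X$$
exhibit $X$ as the coend $\int^W W^*\otimes P\otimes W$ [DS, BV].

**(F4)** Let $\mathrm{Gr}$ be the Grothendieck ring of $\mathcal B$. Let $K$ be the split Grothendieck group of projectives, with basis the projective covers $P_X$ of the simple objects $X$. Then $K$ is a $\mathrm{Gr}$-module and a commutative ring, possibly without unit. The Cartan map $\kappa:K\to\mathrm{Gr}$ is $\mathrm{Gr}$-linear, and $xy=\kappa(x)y$.

Define $\tau:K\to\mathbb Z$ by $\tau(P)=\dim\operatorname{Hom}(\mathbf 1,P)$. Projectives and injectives coincide, so $(\tau(P_X\otimes Y))_{X,Y}$ is a permutation matrix. The regular element $R=\sum_X\operatorname{FPdim}(X)P_X$ satisfies
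$$VR=\operatorname{FPdim}(V)R,\qquad R^2=DR,\qquad\tau(R)=1.$$
The last equality holds because the injective hull of $\mathbf 1$ is the projective cover of an invertible object [EGNO, §§6.1, 6.4].

**(F5)** If a finite tensor category is not semisimple and has a natural isomorphism $\mathrm{id}\cong(-)^{**}$, not necessarily monoidal, then its Cartan matrix is degenerate over $k$ [EO, Thm. 2.16]. A braided category has such an isomorphism, the Drinfeld isomorphism.

**(F6)** Let $\mathcal B$ be non-degenerate and ribbon over $\mathbb C$, and let $\operatorname{ptr}$ be the right partial trace. Then $V\mapsto(\operatorname{ptr}_V M_{X,V})_X$ defines an injective algebra map $\mathrm{Gr}\otimes\mathbb C\to\operatorname{End}(\mathrm{id}_{\mathcal B})$ [S3; GR, §2]. Moreover, $\mathcal B$ has a simple projective object [GR, Thm. 1.2].

### 2.2. Braid identities

By naturality, $M$ commutes with every $f\otimes g$. The hexagon axioms give
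$$M_{U\otimes V,W}(M_{U,V}\otimes1)=(1\otimes M_{V,W})M_{U,V\otimes W}.\tag{1}$$

On $V^{\otimes n}$ put $\delta_n=c_{V,V^{\otimes(n-1)}}$ and $\rho_n=c_{V^{\otimes(n-1)},V}$. The full twist is defined by $\Delta_0=\mathrm{id}$ and
$$\Delta_n=(\Delta_{n-1}\otimes1)M_{V^{\otimes(n-1)},V}=(\Delta_{n-1}\otimes1)\delta_n\rho_n.$$
As in the braid group, $\delta_n^n=\rho_n^n=\Delta_n$. Set
$$E_n=(\Delta_{n-1}\otimes1)\delta_n=\rho_n^{\,n-1},\qquad\text{so that}\qquad E_n^n=\Delta_n^{\,n-1}.\tag{2}$$
The full twist is a product of commuting monodromies. So if $M^N$ is unipotent, or is the identity, then the same holds for $\Delta_n^N$.

Define $z_V\in\operatorname{End}(V)$ by
$$(z_V\otimes1)\mathrm{coev}_V=M_{V,V^*}\mathrm{coev}_V.$$
It is natural in $V$. For every polynomial $f$ we have $(f(z_V)\otimes1)\mathrm{coev}_V=f(M_{V,V^*})\mathrm{coev}_V$. Hence $z$ is invertible. If $M^N$ is unipotent, or is the identity, then the same holds for $z^N$.

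Put $b_W=c_{W,W^*}\mathrm{coev}_W:\mathbf 1\to W^*\otimes W$. This copairing is non-degenerate and dinatural in $W$. For $f:W\otimes Y\to W\otimes Y'$ define
$$\operatorname{tr}_W(f)=(\mathrm{ev}_W\otimes1)(1\otimes f)(b_W\otimes1):Y\to Y'.$$
This operation is natural in $Y$ and $Y'$ and commutes with tensoring on the right. By dinaturality it is cyclic: for $\varphi:W\to W'$ and $f:W'\otimes Y\to W\otimes Y'$,
$$\operatorname{tr}_W(f(\varphi\otimes1))=\operatorname{tr}_{W'}((\varphi\otimes1)f).$$

**Lemma 1.** *For $f:U\otimes V\otimes Y\to U\otimes V\otimes Y'$,*
$$\operatorname{tr}_V\operatorname{tr}_U(f)=\operatorname{tr}_{U\otimes V}\big(f(M_{U,V}\otimes1)\big).\tag{3}$$
*Moreover,*
$$z_{U\otimes V}=(z_U\otimes z_V)M_{U,V}^{-2},\qquad z_{V^*}=(z_V)^*.\tag{4}$$

*Proof.* Let $X=U\otimes V$. The hexagons and naturality give
$$(1\otimes c_{U,V})b_X=c_{U,X^*\otimes V}(1_U\otimes c_{V,X^*})\mathrm{coev}_X=(c_{V,X^*}\otimes1_U)(\mathrm{coev}_V\otimes b_U).$$
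Composing with $1\otimes c_{V,U}$ yields
$$(1\otimes M_{U,V})b_X=c_{V,X^*\otimes U}(\mathrm{coev}_V\otimes b_U)=(1\otimes b_U\otimes1)b_V,$$
which proves (3).

For the reverse braiding, the same identity holds with $M^{-1}$ and $b'_W=c_{W^*,W}^{-1}\mathrm{coev}_W$. Since $b_W=(1\otimes z_W)b'_W$, comparing the two identities gives the first formula in (4). Apply that formula on $V\otimes V^*$ to $\mathrm{coev}_V$, using $z_{\mathbf 1}=1$. We get $(z_V^{-1}\otimes z_{V^*})\mathrm{coev}_V=\mathrm{coev}_V$, which is the second formula. ∎

## 3. A trace formula

For a projective object $P$ and $n\ge1$, let
$$\nu_n(P)=\operatorname{Tr}\big(E_n\mid\operatorname{Hom}(\mathbf 1,P^{\otimes n})\big)\in k.$$
Thus $\nu_1(P)=\tau(P)\cdot1_k$. The next result is a non-semisimple, non-pivotal substitute for the formula of [NS] expressing indicators through the twist of the center.

**Proposition 2.** *Let $\mathcal B$ be non-degenerate with $M^N$ unipotent, and let $P$ be projective. There are an operator $\Theta$ on a finite-dimensional vector space, a vector $\eta$ and a linear form $\lambda$ such that*
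$$\nu_n(P)=\lambda(\Theta^{n-1}\eta)\qquad(n\ge1)$$
*and $\Theta^N$ is unipotent. If $M^N=\mathrm{id}$, then $\Theta^N=\mathrm{id}$.*

*Proof.* Let $(X,\gamma)$ be a central object. For $a\in\operatorname{Hom}_{\mathcal B}(P,X)$ and $g:W\otimes P\to P\otimes W$, put
$$g\cdot a=\operatorname{tr}_W\big(\gamma_W(a\otimes1_W)g\big)\in\operatorname{Hom}_{\mathcal B}(P,X).$$
Define $\Theta_X(a)=\mathrm{id}_{P\otimes P}\cdot a$, taking $W=P$.

*Step 1: for $W=P^{\otimes m}$ we have $\Theta_X^m(a)=(\Delta_m\otimes1_P)\cdot a$.*

This is clear for $m=0$. For any $W$ and $g$, multiplicativity of $\gamma$ and (3) give
$$\Theta_X(g\cdot a)=\operatorname{tr}_P\operatorname{tr}_W\big(\gamma_{W\otimes P}(a\otimes1_{W\otimes P})(g\otimes1_P)\big)=\big(gM_{W,P}\otimes1_P\big)\cdot a.$$
The claim follows from the recursion defining $\Delta_m$.

*Step 2: the formula for $\nu_n(P)$.*

For $g:W\otimes P\to P\otimes W$ put
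$$\ell_W(g)=\operatorname{Tr}\big(g\,c_{P,W}\mid\operatorname{Hom}(\mathbf 1,P\otimes W)\big).$$
Let $\varphi:W\to W'$ and $g:W'\otimes P\to P\otimes W$. Naturality of $c$ and cyclicity of the ordinary trace give
$$\ell_W(g(\varphi\otimes1))=\ell_{W'}((1\otimes\varphi)g).$$
The map $g\mapsto(1\otimes g)(b_{W'}\otimes1)$ is a natural bijection
$$\operatorname{Hom}(W'\otimes P,P\otimes W)\cong\operatorname{Hom}(P,W'^*\otimes P\otimes W).$$
Under it, $\ell$ becomes a dinatural family of linear forms on the spaces $\operatorname{Hom}(P,W^*\otimes P\otimes W)$.

Now take $(X,\gamma)$ and $\eta$ from (F3). Since $P$ is projective, $\operatorname{Hom}(P,-)$ is exact. It therefore has a right adjoint and preserves coends. So $\ell$ factors through a linear form $\lambda$ on $\operatorname{Hom}_{\mathcal B}(P,X)$:
$$\ell_W(g)=\lambda\big(i_W(1\otimes g)(b_W\otimes1)\big)=\lambda(g\cdot\eta).$$
Take $W=P^{\otimes(n-1)}$ and $g=\Delta_{n-1}\otimes1$. Then $g\,c_{P,W}=E_n$, and Step 1 gives $\nu_n(P)=\lambda(\Theta_X^{n-1}\eta)$.

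*Step 3: the spectrum of $\Theta_X$.*

The operator $\Theta_X$ is natural for morphisms of central objects, and $\operatorname{Hom}(P,-)$ preserves surjections. So it suffices to treat $X=U\otimes V$ as in (F2).

By cyclicity of $\operatorname{tr}$ and naturality of $\gamma$,
$$\Theta_X(a)=\operatorname{tr}_X\big((a\otimes1)\gamma_P\big)=\operatorname{tr}_X\big(\gamma_X(1\otimes a)\big)=t\circ a,\qquad t:=\operatorname{tr}_X(\gamma_X).$$
We have $(\mathrm{ev}_X\otimes1)(1\otimes\gamma_X)(\gamma_{X^*}\otimes1)=1\otimes\mathrm{ev}_X$. Hence $t$ is determined by
$$(t\otimes1)\mathrm{coev}_X=\gamma_{X^*}^{-1}c_{X,X^*}\mathrm{coev}_X=(1_U\otimes M_{V,X^*})\mathrm{coev}_X.$$
By (1),
$$1_U\otimes M_{V,X^*}=M_{X,X^*}(M_{U,V}\otimes1)M_{U,V\otimes X^*}^{-1}.$$
Naturality with respect to $\mathrm{coev}_V\otimes1_{U^*}$ gives $M_{U,V\otimes X^*}^{-1}\mathrm{coev}_X=(z_U^{-1}\otimes1)\mathrm{coev}_X$. Therefore
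$$t=M_{U,V}\,(z_U^{-1}\otimes1)\,z_{U\otimes V}.$$
The three factors commute. The $N$-th power of each is unipotent, and is the identity if $M^N=\mathrm{id}$. ∎

## 4. Proof of Theorem A

Assume $M^N=\mathrm{id}$ with $N$ invertible in $k$. Let $p=\operatorname{char}k$ if this is positive, and otherwise let $p$ be any prime not dividing $N$. Choose a power $n>1$ of $p$ with $n\equiv1\pmod N$.

For projective $P$, Proposition 2 gives $\nu_n(P)=\nu_1(P)=\tau(P)\cdot1_k$. By (2), $E_n^n=\mathrm{id}$. So the eigenvalues of $E_n$ equal $1$ in characteristic $p$, and are $p$-power roots of unity in characteristic zero. The space on which $E_n$ acts has dimension $\tau(P^n)$. In both cases we obtain
$$\tau(P^n)\equiv\tau(P)\pmod p.$$
The map $x\mapsto x^n$ is additive on the commutative ring $K/pK$. Hence $\tau(x^n)=\tau(x)$ for all $x\in K/pK$.

Suppose $x\in K/pK$ has $\kappa(x)=0$ in $\mathrm{Gr}/p\,\mathrm{Gr}$. For a simple object $Y$ put $y=Yx$. Then $y^2=\kappa(y)y=0$, so $\tau(Yx)=\tau(y^n)=0$. By (F4) this forces $x=0$.

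Thus the Cartan determinant is nonzero modulo $p$, and hence nonzero in $k$. By (F5), $\mathcal B$ is semisimple.

Now let $k=\mathbb C$. If $M$ is diagonalizable, then $M^{N(\mathcal B)}=\mathrm{id}$, so $\mathcal B$ is semisimple. Conversely, if $\mathcal B$ is semisimple, then $z$ is diagonalizable, and so is $M$ by (4). ∎

## 5. Primes dividing the dimension divide the quasi-exponent

From now on $k=\mathbb C$ and $N=N(\mathcal B)$.

**Lemma 3.** *Let $F\in\mathbb C[x]$ take algebraic values at infinitely many integers. Then $F$ has algebraic coefficients. For each $\mathfrak p$ over $p$, we have $F(p^j)-F(0)\in\mathfrak p\overline{\mathbb Z}_{\mathfrak p}$ for all large $j$.*

*Proof.* The first claim follows by interpolation. For the second, the $\mathfrak p$-adic valuation of each nonconstant term of $F(p^j)$ tends to infinity. ∎

**Proposition 4.** *If $\mathcal B$ is non-degenerate and $p\nmid N$, then $D\notin\mathfrak p$ for every $\mathfrak p$ over $p$.*

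*Proof.* Let $X$ be simple. By Proposition 2 there is a polynomial $F_X$ with
$$F_X(n)=\nu_n(P_X)\qquad\text{for all }n\ge1\text{ with }n\equiv1\pmod N.$$
For these $n$, the operator $E_n^n$ is unipotent by (2). So $F_X(n)$ is a sum of $\tau(P_X^n)$ roots of unity of order dividing $n$. By Lemma 3,
$$C=\sum_X\operatorname{FPdim}(X)\,F_X(0)$$
is an algebraic number. It does not depend on any choice of prime.

Let $\mathfrak p$ lie over a prime $p\nmid N$, and put $n=p^{j!}$ with $j$ large. Then $n\equiv1\pmod N$, and
$$F_X(0)\equiv F_X(n)\equiv\tau(P_X^n)\pmod{\mathfrak p}.$$
The residue of each algebraic integer lies in a finite field. So for large $j$ we also have $\operatorname{FPdim}(X)^n\equiv\operatorname{FPdim}(X)$ for all simple $X$, and $D^n\equiv D$. Since $K$ is commutative,
$$R^n\equiv\sum_X\operatorname{FPdim}(X)P_X^n\pmod{\mathfrak p}.$$
Applying $\tau$ and using (F4), we find
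$$C\equiv\tau(R^n)=D^{n-1}\equiv\begin{cases}1&\text{if }D\notin\mathfrak p,\\0&\text{if }D\in\mathfrak p.\end{cases}\tag{5}$$

For all but finitely many $p$ the first case holds. A nonzero algebraic number has positive valuation above only finitely many rational primes, so $C=1$. Therefore the second case of (5) never occurs. ∎

## 6. Primes dividing the quasi-exponent divide the dimension

This direction does not use non-degeneracy.

**Proposition 5.** *Let $\mathcal B$ be any braided finite tensor category over $\mathbb C$. If $D\notin\mathfrak p$ for some $\mathfrak p$ over $p$, then $p\nmid N$.*

*Proof.*

*Step 1: a ring that records the monodromy.*

Consider the abelian category of pairs $(V,t)$, where $t\in\operatorname{Aut}(V)$ and $t^N$ is unipotent. Define
$$(V,t)\otimes(V',t')=\big(V\otimes V',\,M_{V,V'}(t\otimes t')\big).$$
This product is biexact. It is associative by (1), and commutative up to the isomorphism $c$. The Grothendieck ring $\widehat A$ has basis $(X,\zeta)$, where $X$ is simple and $\zeta^N=1$. The coefficient of $(X,\zeta)$ in $(V,t)$ is the algebraic multiplicity of $\zeta$ as an eigenvalue of $t$ on $\operatorname{Hom}(P_X,V)$.

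Let $A$ be the quotient of $\widehat A$ by the relations $(\mathbf 1,\zeta)=1$ for $\zeta$ of order prime to $p$. It has a basis consisting of the $(X,\zeta)$ with $\zeta$ of $p$-power order, and its structure constants are nonnegative. Call $(X,\zeta)$ *singular* if $\zeta\ne1$. Let $A_0$ be the span of the $(X,1)$.

It suffices to show that no product $(X,1)(Y,1)$ contains a singular basis element. Indeed, the eigenvalues of $M_{X,Y}$ then have order prime to $p$ for all simple $X,Y$. By composition series the same holds for all objects, so $p\nmid N$.

*Step 2: there is a constant $h$ such that, for all $x\in A\otimes\mathbb Z_p$ and $j\ge h$, the singular coefficients of $x^{p^j}$ are divisible by $p^{j-h}$.*

The braided category $\mathcal B$ is described by finitely many scalars. It is the module category of a finite-dimensional algebra, its tensor product is given by a finite-dimensional bimodule, and its constraints are given by bimodule maps. So it is defined over a finitely generated field $k_0\subset\mathbb C$. Enlarge $k_0$ so that it contains the $N$-th roots of unity and so that all simple objects and their projective covers are defined over it. Then $k_1=k_0\cap\overline{\mathbb Q}$ is a number field. Let $p^h$ be the $p$-part of $[k_1:\mathbb Q]$.

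Nonnegative integer combinations of basis elements are dense in $A\otimes\mathbb Z_p$. So we may assume that $x$ is the class of a direct sum $(V,t)$ of simple pairs. Such a pair is defined over $k_0$.

Put $n=p^j$ and $T=\rho_n\circ(t\otimes1\otimes\dots\otimes1)$. By naturality $T^n=\Delta_n\,t^{\otimes n}$, so
$$(V,t)^{\otimes n}=(V^{\otimes n},T^n).$$
The eigenvalues of $T$ on $\operatorname{Hom}(P_X,V^{\otimes n})$ are roots of unity, and $T$ is defined over $k_0$. Its characteristic polynomial therefore has coefficients in $k_1$.

Let $\zeta$ be an $N$-th root of unity of order divisible by $p$. In $\widehat A$, the coefficient of $(X,\zeta)$ in $(V,t)^{\otimes n}$ counts, with multiplicity, the eigenvalues $\xi$ of $T$ with $\xi^n=\zeta$. This multiset is stable under $\operatorname{Gal}(\overline{\mathbb Q}/k_1)$.

Each such $\xi$ has order divisible by $p^{j+1}$, so $p^j$ divides $[\mathbb Q(\xi):\mathbb Q]$. Hence its orbit size $[k_1(\xi):k_1]$ is divisible by $p^{j-h}$. So the coefficient is divisible by $p^{j-h}$. Singular coefficients in $A$ are sums of such coefficients, which proves the claim.

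*Step 3: idempotents have no singular coefficients.*

Let $L\subset\mathbb R$ be the number field generated by the Frobenius–Perron dimensions of objects. Let $\mathcal O$ be the completion of its ring of integers at the prime below $\mathfrak p$. By Hensel's lemma, the idempotents of a finite commutative $\mathcal O$-algebra correspond bijectively to those of its quotient by the Jacobson radical.

The ring $A\otimes\mathbb Z_p$ is a product of complete local rings with finite residue fields. The $\mathbb Z_p$-span of their Teichmüller representatives is a subring $\Sigma$, and $\Sigma/p\Sigma$ is the product of these residue fields.

Each Teichmüller representative $x$ satisfies $x=x^{p^j}$ for arbitrarily large $j$. By Step 2, $\Sigma\subset A_0\otimes\mathbb Z_p$. The map $\Sigma\otimes_{\mathbb Z_p}\mathcal O\to A\otimes\mathcal O$ is an isomorphism modulo Jacobson radicals. So every idempotent of $A\otimes\mathcal O$ lies in $A_0\otimes\mathcal O$.

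*Step 4: positivity.*

By hypothesis $D$ is a unit of $\mathcal O$. So
$$e=\kappa(R)/D=\sum_Xe_XX$$
is an idempotent of $\mathrm{Gr}\otimes\mathcal O$. Each $e_X$ lies in $L$ and is a strictly positive real number.

The ring map $\pi:A\to\mathrm{Gr}$, $(X,\zeta)\mapsto X$, is surjective. Its kernel is generated by the elements $(\mathbf 1,\zeta)-1$, which are nilpotent modulo $p$. Thus $e$ lifts to an idempotent $\tilde e\in A\otimes\mathcal O$. Since $\pi$ is bijective on $A_0$, Step 3 forces
$$\tilde e=\sum_Xe_X\,(X,1).$$

The identity $\tilde e^2=\tilde e$ has coefficients in $L$, so it holds in $A\otimes\mathbb R$. For a singular basis element $(Z,\zeta)$ it says
$$\sum_{X,Y}e_Xe_Y\,\big[(X,1)(Y,1):(Z,\zeta)\big]=0.$$
The multiplicities are nonnegative and every $e_X$ is positive. So all these multiplicities vanish, as required. ∎

Propositions 4 and 5 prove the first assertion of **Theorem B**. The second follows by taking $\mathcal B=\mathcal Z(\mathcal C)$ and using (F1). ∎

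## 7. Prime power dimension

**Theorem 6.** *Let $\mathcal B$ be non-degenerate over $\mathbb C$ with $D=p^r$ for an odd prime $p$, and let $\mathfrak p$ lie over $p$. Then $\mathcal B$ is integral and has a ribbon structure for which*
$$\dim V\equiv\operatorname{FPdim}V\pmod{\mathfrak p}\qquad\text{for all }V.$$
*If $\mathcal B$ is not semisimple, then $p$ divides the Frobenius–Perron dimension of every projective object, and $r\ge3$.*

The bound $r\ge3$ is attained by the small quantum group $u_q(\mathfrak{sl}_2)$.

*Proof.*

*Integrality.* This is a standard argument. Put $d_X=\operatorname{FPdim}X$, so that $D=\sum_{X,Y}[P_X:Y]d_Xd_Y$. A Galois automorphism $s$ fixes $D$ and satisfies $|s(d_X)|\le d_X$. Hence $s(d_X)s(d_Y)=d_Xd_Y$ whenever $[P_X:Y]\ne0$. So there are signs $\epsilon_X$ with $s(d_X)=\epsilon_Xd_X$ and $s(\operatorname{FPdim}P_X)=\epsilon_X\operatorname{FPdim}P_X$.

Suppose the character $s\circ\operatorname{FPdim}$ of $\mathrm{Gr}$ differs from $\operatorname{FPdim}$. By (F4), its linear extension vanishes on $\kappa(R)$, so $\sum_X\epsilon_Xd_X\operatorname{FPdim}P_X=0$. Then $D/2$ is an algebraic integer, which is false. Thus all $d_X$ are integers.

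*Ribbon structure.* By Proposition 5, $N$ is a power of $p$, hence odd. By Jordan decomposition, an element of a finite-dimensional algebra with unipotent $N$-th power has a unique square root with unipotent $N$-th power. Let $\theta\in\operatorname{End}(\mathrm{id}_{\mathcal B})$ be this square root of $z^{-1}$. Uniqueness and (4) give
$$\theta_{U\otimes V}=(\theta_U\otimes\theta_V)M_{U,V},\qquad\theta_{V^*}=(\theta_V)^*.$$
So $\theta$ is a ribbon structure. Its eigenvalues are $p$-power roots of unity.

*A cabling identity.* Let $X$ and $V$ be simple. We claim that, for $n\ge1$,
$$\operatorname{ptr}_{V^{\otimes n}}\big(M_{X,V^{\otimes n}}(1_X\otimes\delta_n)\big)=\theta_V^{\,n-1}\operatorname{ptr}_V\big(M_{X,V}^n\big).\tag{6}$$

On $X\otimes V^{\otimes n}$, let $\sigma_i$ be the braiding of the $i$-th and $(i+1)$-st copies of $V$. Omitting identity factors, $\delta_i=\sigma_{i-1}\cdots\sigma_1$. Put $J_i=\delta_iM_{X,V}\delta_i^{-1}$. The braid relations give $M_{X,V^{\otimes n}}=J_1\cdots J_n$, and by definition
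$$J_n^m\delta_n=\sigma_{n-1}J_{n-1}^m\delta_{n-1}.$$
Since $\operatorname{ptr}_V(c_{V,V})=\theta_V$, closing the last strand sends
$$J_1\cdots J_{n-1}J_n^m\,\delta_n\quad\text{to}\quad\theta_V\,J_1\cdots J_{n-2}J_{n-1}^{m+1}\,\delta_{n-1}.$$
Iterating proves (6).

*The congruence.* By (F6), the character $\operatorname{FPdim}$ extends to the finite-dimensional commutative algebra $\operatorname{End}(\mathrm{id}_{\mathcal B})$. Every character of that algebra is evaluation on a simple object. So we can fix a simple $X$ with
$$\operatorname{ptr}_W(M_{X,W})=\operatorname{FPdim}(W)\,\mathrm{id}_X\qquad\text{for all }W.$$

Let $V$ be simple, and decompose $V^{\otimes n}=\bigoplus_\xi W_\xi$ into generalized eigenobjects of $\delta_n$. Partial traces are additive along invariant filtrations [GR, Lemma 2.1]. Hence the left side of (6) is the scalar $\sum_\xi\xi\operatorname{FPdim}(W_\xi)$.

Since $M^N$ is unipotent, there is a polynomial $G$ with $\operatorname{ptr}_V(M_{X,V}^n)=G(n)\,\mathrm{id}_X$ for all multiples $n\ge0$ of $N$. These values are algebraic by (6), and $G(0)=\dim V$.

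Take $n=p^j$ with $j$ large. Since $\delta_n^{nN}=\Delta_n^N$ is unipotent, every $\xi$ is a $p$-power root of unity. Lemma 3 and (6) give
$$\dim V\equiv G(n)\equiv\sum_\xi\operatorname{FPdim}(W_\xi)=\operatorname{FPdim}(V)^n\equiv\operatorname{FPdim}(V)\pmod{\mathfrak p}.$$
By additivity this holds for all objects.

*The non-semisimple case.* Here $\dim P=0$ for every projective $P$, since otherwise $\mathbf 1$ would be a summand of the projective object $P\otimes P^*$. Hence $p\mid\operatorname{FPdim}P$. By (F6) there is a simple projective object $Y$, and $Y\not\cong\mathbf 1$. Therefore
$$D\ge\operatorname{FPdim}(Y)^2+\operatorname{FPdim}(P_{\mathbf 1})>p^2.\qquad∎$$

**Proof of Theorem C.** Let $\operatorname{FPdim}\mathcal C=p$. If $p$ is odd, then $\mathcal Z(\mathcal C)$ has dimension $p^2$ and is semisimple by Theorem 6. So $\mathcal C$ is semisimple by (F1).

If $p=2$ and $\mathcal C$ were not semisimple, then $\operatorname{FPdim}P_{\mathbf 1}\ge2$, so $\mathbf 1$ would be the only simple object. In characteristic zero this forces $\mathcal C=\operatorname{Vec}$ [EO], a contradiction.

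Thus $\mathcal C$ is a fusion category, and [ENO, Cor. 8.30] gives $\mathcal C\simeq\operatorname{Vec}_{\mathbb Z/p}^\omega$. ∎

## 8. Hopf algebras and vertex operator algebras

**Proof of Corollary D.**

(1) In any characteristic the eigenvalues of $u$ are roots of unity [EG1, Thm. 4.8]. So if $u$ is semisimple, its order $N$ is finite and invertible in $k$. The monodromy of $\operatorname{Rep}D(H)$ has the same order [EG1, Thm. 2.5]. By Theorem A, $D(H)$ is semisimple. Hence so are its Hopf subalgebras $H$ and $H^{*\rm cop}$.

(2) Over $\mathbb C$, an element of finite order is semisimple, so (1) applies. The converse is [EG1, Thm. 4.3].

(3) This is Theorem B for $\mathcal C=\operatorname{Rep}H$.

(4) The order of $S^2$ divides $\operatorname{qexp}(H)$ [EG2, Prop. 2.5]. Apply (3).

(5) For pointed $H$ we have $\operatorname{qexp}(H)=\exp G(H)$ [EG2, Thm. 4.6]. Apply (3). For a Nichols algebra, take $H$ to be its bosonization with $\mathbb CG$. ∎

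**Remark.** Part (4) gives a short second proof of the odd case of the recent theorem of Zhen, Liu and Yu [ZLY] that Hopf algebras of dimension $pq$ are semisimple. Let $p<q$ be odd primes and let $H$ be non-semisimple of dimension $pq$. Ng [Ng] showed that $S^{4p}=\mathrm{id}$ and that $p^2$ divides $\operatorname{Tr}(S^{2p})$. By (4), $S^2$ has odd order, so $S^{2p}=\mathrm{id}$. Then $p^2\mid pq$, a contradiction.

**Proof of Corollary E.** By McRae [M, Thm. 4.5], the grading-restricted generalized $V$-modules form a non-degenerate finite ribbon category. Its twist is $\theta=e^{2\pi iL(0)}$. If $L(0)$ is always diagonalizable, then so is
$$M_{U,W}=\theta_{U\otimes W}(\theta_U\otimes\theta_W)^{-1},$$
being a product of commuting diagonalizable endomorphisms. By Theorem A the category is semisimple. For $C_2$-cofinite $V$ this is rationality. ∎

## References

[BNRW] P. Bruillard, S.-H. Ng, E. Rowell, Z. Wang, *Rank-finiteness for modular categories*, J. Amer. Math. Soc. 29 (2016).

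[BV] A. Bruguières, A. Virelizier, *Quantum double of Hopf monads and categorical centers*, Trans. Amer. Math. Soc. 364 (2012).

[DS] B. Day, R. Street, *Centres of monoidal categories of functors*, Contemp. Math. 431 (2007).

[E1] P. Etingof, *On Vafa's theorem for tensor categories*, arXiv:math/0207007.

[E2] P. Etingof, *Frobenius–Perron dimensions of integral $\mathbb Z_+$-rings and applications*, arXiv:1812.06556.

[EG1] P. Etingof, S. Gelaki, *On the exponent of finite-dimensional Hopf algebras*, arXiv:math/9812151.

[EG2] P. Etingof, S. Gelaki, *On the quasi-exponent of finite-dimensional Hopf algebras*, arXiv:math/0109196.

[EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.

[ENO] P. Etingof, D. Nikshych, V. Ostrik, *On fusion categories*, Ann. of Math. 162 (2005).

[EO] P. Etingof, V. Ostrik, *Finite tensor categories*, Mosc. Math. J. 4 (2004).

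[GR] A. Gainutdinov, I. Runkel, *Projective objects and the modified trace in factorisable finite tensor categories*, arXiv:1703.00150.

[KMN] Y. Kashina, S. Montgomery, S.-H. Ng, *On the trace of the antipode and higher indicators*, arXiv:0910.1628.

[KSZ] Y. Kashina, Y. Sommerhäuser, Y. Zhu, *On higher Frobenius–Schur indicators*, arXiv:math/0311199.

[L1] K. Li, *Note on invariance and finiteness for the exponent of Hopf algebras*, arXiv:2010.06872.

[L2] N. Li, *Exponents of factorized groups and Kashina's conjecture for group-theoretical Hopf algebras*, arXiv:2608.14972.

[LZ] K. Li, S. Zhu, *On the exponent of finite-dimensional non-cosemisimple Hopf algebras*, arXiv:1807.09450.

[M] R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.

[Ng] S.-H. Ng, *Non-semisimple Hopf algebras of dimension $p^2$*, J. Algebra 255 (2002).

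[NS] S.-H. Ng, P. Schauenburg, *Frobenius–Schur indicators and exponents of spherical categories*, arXiv:math/0601012.

[S1] K. Shimizu, *On indicators of Hopf algebras*, arXiv:1106.2936.

[S2] K. Shimizu, *Non-degeneracy conditions for braided finite tensor categories*, Adv. Math. 355 (2019).

[S3] K. Shimizu, *The monoidal center and the character algebra*, J. Pure Appl. Algebra 221 (2017).

[WY] H. Wang, J. Yang, *Equivalence between rationality and modular invariance under $C_2$-cofiniteness*, arXiv:2610.36565.

[ZLY] X. Zhen, G. Liu, J. Yu, *Hopf algebras of dimension $pq$ are trivial*, arXiv:2611.39864.
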